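\documentclass[11pt,twoside]{article}
\usepackage{amssymb,amsmath,amsthm,times,hyperref}
\usepackage[margin=1in]{geometry}
\allowdisplaybreaks

\def\R{\mathbb R}
\def\Sp{\mathbb S}
\def\cA{\mathcal A}
\def\cC{\mathcal C}
\def\cD{\mathcal D}
\def\cE{\mathcal E}
\def\cH{\mathcal H}
\def\cJ{\mathcal J}
\def\cK{\mathcal K}
\def\cN{\mathcal N}
\def\cS{\mathcal S}
\def\cT{\mathcal T}
\def\cV{\mathcal V}
\def\cX{\mathcal X}
\def\p{\partial}
\def\ve{\varepsilon}
\def\bve{\bar\varepsilon}
\def\dl{\delta}
\def\ka{\kappa}
\def\la{\lambda}
\def\ls{\lesssim}
\def\dive{\operatorname{div}}
\def\curl{\operatorname{curl}}
\newcommand{\w}[1]{\langle {#1} \rangle}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{remark}{Remark}[section]
\numberwithin{equation}{section}

\title{Global smooth solutions of the three dimensional Boltzmann equation
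with sound waves much larger than the Knudsen number}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
For the 3D hard sphere Boltzmann equation with Knudsen number $\ka$, the classical
perturbation theory gives global smooth solutions near a Maxwellian when the
perturbation has size $O(\ka)$. We prove that only the vorticity and the entropy
variation need to be that small. The acoustic part of the data may have size
$\ve\sim1/|\log\ka|$, and the microscopic part may have a small size independent of
$\ka$. In particular, every acoustic amplitude $\ve=\ka^a$ with $a>0$ is allowed for
small $\ka$, and damped linear acoustics then describes the solution uniformly in
time. For a fixed compactly supported acoustic profile we find the exact threshold
for uniform stability. The solution is global and remains $O(\ve)$ in Sobolev norms
if $\ve|\log\ka|$ stays below, and away from, the John--H\"ormander constant $\tau_*$
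of the Euler equations, while this bound fails if $\ve|\log\ka|\ge\tau_*$. The proof
combines weighted energies for a viscous irrotational wave, a pointwise estimate
that records both dispersion and damping, and a good unknown for the kinetic
remainder.
\end{abstract}

\tableofcontents

\section{Introduction}
\subsection{The problem and the main results}

We study the global existence of smooth solutions to the Boltzmann equation
\begin{equation}\label{Boltz}
\p_tF+v\cdot\nabla_xF=\frac1\ka Q(F,F),\qquad F(0,x,v)=F^0(x,v)\ge0,
\end{equation}
where $(t,x,v)\in[0,\infty)\times\R^3\times\R^3$ and $0<\ka\le1$ is the Knudsen
number. The hard sphere collision operator is
\[
Q(F,G)=\frac12\int_{\R^3}\int_{\Sp^2}|(v-v_*)\cdot\mathbf n|
\big(F'G'_*+F'_*G'-FG_*-F_*G\big)\,d\mathbf n\,dv_*,
\]
with $v'=v-((v-v_*)\cdot\mathbf n)\mathbf n$ and
$v_*'=v_*+((v-v_*)\cdot\mathbf n)\mathbf n$. The rest state is
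$\mu(v)=(2\pi)^{-3/2}e^{-|v|^2/2}$.

Consider a perturbation of $\mu$ with amplitude $\ve$ and length scale one, so that
$\ve/\ka$ is the Reynolds number. For fixed $\ka$, the global theory goes back to
Ukai \cite{Ukai}; see \cite{Guo04,LYY} for energy methods. The versions which are
uniform in $\ka$ assume that $\ve/\ka$ is small \cite{BU,Guo06,JJ}, or that it is a
fixed number and the limiting incompressible flow is global \cite{GT}. In
particular, the global-in-time acoustic limit of Jang and Jiang \cite{JJ}, on the
torus, is proved at amplitude $O(\ka)$, a restriction which they point out is not
optimal.

For $\ve\gg\ka$, smooth solutions have been built around Euler flows on finite time
intervals by Nishida \cite{Nishida}, Caflisch \cite{Caflisch}, and Guo, Jang and
Jiang \cite{GJJ}. The last paper justifies the acoustic limit for all
$\ka\ll\ve\ll1$, locally in time. Among recent works, \cite{DuanLi} obtains global
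solutions when the perturbation of the constant state is $O(\ka)$, and the high
Reynolds number estimates of \cite{BaeKim} are local in time in three dimensions.
Renormalized solutions \cite{DL} are global, but their theory provides neither
regularity nor uniqueness; their acoustic limit was proved in \cite{GL,JLM} for
$\ve=O(\ka^{1/2})$.

The Euler equations suggest that different parts of the data should be measured
separately. Hou and Yin \cite{HouYin} proved that a 3D isentropic polytropic flow
of size $\ve$, with vorticity of size $\dl'$, stays smooth up to a time
$\min\{e^{c_0/\ve},c_0/\dl'\}$. In \eqref{Boltz}, viscosity and heat conduction
become effective at time $1/\ka$. Both Euler time scales exceed $1/\ka$ when
$\ve\ll1/|\log\ka|$ and $\dl'\ll\ka$. This leads to the following question.

\smallskip
{\it Does \eqref{Boltz} have global smooth solutions near $\mu$ when
$\ve/\ka\to\infty$? How large can a sound wave be, in terms of $\ka$, if the
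solution is to remain of size $O(\ve)$ for all time?}
\smallskip

To state the answer, we attach to $U=(\sigma,u)\in\R\times\R^3$ the Maxwellian
\begin{equation}\label{Maxw}
M[U](v)=\mu\Big(\frac{v-u}{s}\Big),\qquad s=1+\frac{\sigma}{\sqrt{15}}.
\end{equation}
It has density $s^3$, velocity $u$, temperature $s^2$, and the same specific entropy
as $\mu$. The sound wave will be the solution of
\begin{equation}\label{wave}
\left\{
\begin{aligned}
&\p_t\sigma+u\cdot\nabla\sigma+(c+\tfrac13\sigma)\dive u=\nu\Delta\sigma,\\
&\p_tu+u\cdot\nabla u+(c+\tfrac13\sigma)\nabla\sigma=\nu\Delta u,\\
&U(0)=U^0=(\sigma^0,u^0),\qquad\curl u^0=0.
\end{aligned}\right.
\end{equation}
Here $c=\sqrt{5/3}$ and $\nu=d\ka$, where the absolute constant $d>0$ is the sound
attenuation coefficient defined in \eqref{d:def}.

Fix an integer $N\ge2$. Let $\ell\in(0,\frac1{10}]$ be a small number depending only
on $N$, and put $\mu_\ell(v)=\mu(v/\sqrt{1-\ell})$ and
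$\nabla_\ell=(\nabla_x,\ell\nabla_v)$. The spaces $\cH^k$ and $\cH^k_\pm$ have the
norms
\[
\|R\|_k^2=\sum_{|\gamma|\le k}\iint\frac{|\nabla_\ell^\gamma R|^2}{\mu_\ell}\,dxdv,
\qquad
\|R\|_{k,\pm}^2=\sum_{|\gamma|\le k}\iint\w v^{\pm1}
\frac{|\nabla_\ell^\gamma R|^2}{\mu_\ell}\,dxdv,
\]
where $\w v=(1+|v|^2)^{1/2}$. A \emph{solution} of \eqref{Boltz} on an interval $I$
always means $F\ge0$ with
$F-\mu\in C(I;\cH^{N+2})\cap L^2_{\rm loc}(I;\cH_+^{N+2})$. The fluid moments are
denoted by $\Pi R=\int(1,v,|v|^2)R\,dv$.

Given $F^0$ and a Schwartz function $U^0$ with $\curl u^0=0$, we set
\begin{equation}\label{sizes}
\begin{split}
\ve&=\sum_{|\alpha|\le N+6}\|\w x^{|\alpha|}\p_x^\alpha U^0\|_{L^2},\\
\dl&=\|F^0-M[U^0]\|_{N+2}+\frac1\ka\big\|\Pi(F^0-M[U^0])\big\|_{H^N}.
\end{split}
\end{equation}

\begin{theorem}\label{thm:global}
There are positive constants $\ell,\la,\ve_0,C$, depending only on $N$, with the
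following property. If $0<\ka\le1$ and
\[
\ve\log(e/\ka)+\dl\le\ve_0,
\]
then \eqref{Boltz} and \eqref{wave} have unique global solutions $F$ and $U$, and
for all $t\ge0$,
\begin{gather}
\|F(t)-M[U(t)]\|_N\le C\dl e^{-\la t/\ka}+C(\ve+\dl)\ka,\label{main:F}\\
\|U(t)\|_{H^{N+6}}+\w t\w{\ka t}^{1/4}\|U(t)\|_{W^{N+2,\infty}}\le C\ve.\label{main:U}
\end{gather}
Moreover, $\|F(t)-\mu\|_{L_x^\infty L_v^1}\to0$ as $t\to\infty$.
\end{theorem}

\begin{corollary}\label{cor:acoustic}
In Theorem~\ref{thm:global}, let $(\sigma^L,u^L)$ solve the linearization of
\eqref{wave} at zero, with data $U^0$. Then for all $t\ge0$,
\[
\Big\|F-\mu-\Big(u^L\cdot v+\frac{\sigma^L|v|^2}{\sqrt{15}}\Big)\mu\Big\|_N
\le C\big(\dl e^{-\la t/\ka}+(\ve+\dl)\ka+\ve^2\log(e/\ka)\big).
\]
\end{corollary}

The logarithm cannot be removed from the hypothesis, and for a fixed profile the
best constant can be computed. Let $\tilde\sigma,\tilde\phi\in C_0^\infty(\R^3)$ be
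normalized so that $U^0=\ve(\tilde\sigma,\nabla\tilde\phi)$ has size $\ve$ in
\eqref{sizes}. For $(q,\omega)\in\R\times\Sp^2$ define
\begin{equation}\label{taustar}
\Phi_0(q,\omega)=-\frac1{4\pi}\int_{x\cdot\omega=q}
(\tilde\sigma+\omega\cdot\nabla\tilde\phi)\,dS,\qquad
\tau_*=\Big(\frac4{3c}\max_{q,\omega}(-\p_q^2\Phi_0)\Big)^{-1}.
\end{equation}
The two terms of $\Phi_0$ have opposite parities under
$(q,\omega)\mapsto(-q,-\omega)$. Since the Radon transform is injective,
$\Phi_0\not\equiv0$. Since $\Phi_0$ has compact support, $0<\tau_*<\infty$.

\begin{theorem}\label{thm:sharp}
Let $U^0=\ve(\tilde\sigma,\nabla\tilde\phi)$ and $0<\tau_1<\tau_*$. There is
$\ve_1>0$, depending on $N$, the profile and $\tau_1$, such that the following holds
for $\ve>0$, $\ve+\dl\le\ve_1$ and $0<\ka\le1$.

(i) If $\ve\log(1/\ka)\le\tau_1$, then all conclusions of Theorem~\ref{thm:global}
hold, with $C$ depending also on the profile and $\tau_1$.

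(ii) If $\ve\log(1/\ka)\ge\tau_*$, then the solution of \eqref{Boltz} exists up to
$T=e^{\tau_1/\ve}$, and its density $\rho=\int F\,dv$ satisfies
\[
\|\Delta\rho(T)\|_{L^2}\ge\mathcal I(\tau_1)\,\ve.
\]
The function $\mathcal I$ depends only on the profile, and
$\mathcal I(\tau_1)\to\infty$ as $\tau_1\uparrow\tau_*$.
\end{theorem}

\subsection{Remarks and outline of the proof}

\begin{remark}
Take $F^0=M[U^0]$ in Theorem~\ref{thm:sharp} and let $\ve\to0$. The ratio
$\sup_t\|F(t)-\mu\|_N/\ve$ stays bounded if $\limsup\ve|\log\ka|<\tau_*$, and it
tends to infinity if $\ve|\log\ka|\ge\tau_*$. The threshold is sharp in this sense.
We do not claim that $F$ becomes singular in case (ii), and we do not prove global
existence there. The number $\tau_*$ is the constant in the lifespan bound of John
\cite{John} and H\"ormander \cite{Hormander} for the irrotational Euler flow with
the same data.
\end{remark}

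\begin{remark}
The factor $1/\ka$ in \eqref{sizes} acts only on five moments. If $U^0$ is fitted to
the pressure and to the potential part of the velocity of $F^0$, these moments
measure the solenoidal velocity and the entropy variation. For such modes the scale
$\ka$ is natural, since they obey the incompressible Navier--Stokes--Fourier system
on the time scale $1/\ka$ \cite{BU,GT}. No spatial weight appears in $\dl$, and
$F^0$ need not approach a local Maxwellian as $\ka\to0$.
\end{remark}

\begin{remark}
The function $F(\ka t,\ka x,v)$ solves \eqref{Boltz} with Knudsen number one. For
$F^0=M[U^0]$ with a fixed profile, its relative entropy is of order $\ve^2\ka^{-3}$
and its $L^3_x$ distance to $\mu$ is of order $\ve/\ka$. Both can be arbitrarily
large, so these solutions also lie outside the small entropy theory of \cite{DHWY}.
\end{remark}

\begin{remark}
The closest results known to us concern fluid models. Rousset and Sun \cite{RS}
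proved stability, uniformly in the viscosity, for the Navier--Stokes--Poisson system
with a solenoidal velocity smaller than the viscosity. We borrow from them the device
of solving an exactly irrotational viscous system first. Their waves have integrable
Klein--Gordon decay, whereas sound waves decay like $1/t$ and form shocks. For a
dissipative wave equation in 3D, Jonov and Sideris \cite{JS} obtain global solutions
when the amplitude times the non-null part of the nonlinearity is small compared
with the viscosity.
\end{remark}

The guiding idea comes from \cite{HouYin}. The part of the solution which does not
disperse receives its own, much smaller, energy. The sound wave enters that energy
through coefficients whose decay follows from translations, rotations and scaling.
Here the non-dispersive part is the whole remainder $R=F-M[U]$. The term
$\ka^{-1}Q(R,R)$ forces us to keep $R$ below a small multiple of $\ka$.

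First, we prove the decay rate $\w t^{-1}\w{\ka t}^{-1/4}$ for \eqref{wave}. Its
time integral is of order $\log(e/\ka)$. We use the weighted identities of
\cite{Sideris97,HouYin}, which belong to the method of \cite{KS}, and treat the
viscous term in the manner of \cite{ST}. The constant $\tau_*$ is reached with an
approximate solution of John--H\"ormander type.

Second, we write $R$ in the velocity variable $\xi=(v-u)/s$, in which the linearized
collision operator has a fixed kernel. The good unknown $f$ is obtained by
subtracting the Chapman--Enskog term and a macroscopic corrector proportional to
$\ka\dive u$. With the right value of $d$, this removes the fluid component of every
source term that is linear in $U$ and of order $\ka$.

Third, the change of variable costs velocity weights and one velocity derivative. As
in \cite{Caflisch,LYY,GJJ}, we therefore use a second Maxwellian weight. The
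resulting strong norm relaxes at rate $1/\ka$ to the size of the moments $\Pi R$.
Thus $f$ controls it with no loss of a power of $\ka$. The same estimate handles
the initial layer.

Section~\ref{sect2} collects the collision estimates, the local theory and the vector
fields. Section~\ref{sect3} treats the sound wave, and Section~\ref{sect4} the
kinetic remainder. The main results are deduced in Section~\ref{sect5}.

\section{Preliminaries}\label{sect2}

Constants never depend on $\ka,\ve,\dl$ or time, unless we say so. The constants
$C_*$ and $\la$ are also independent of $\ell$, while $C$ and the constants in $\ls$
may depend on $\ell$. Repeated indices $i,j,k,l$ are summed from $1$ to $3$.

\subsection{The collision operator}

For functions of $\xi\in\R^3$, let $\w{f,g}$ and $|f|_0$ be the inner product and
norm of $L^2$, and let $|f|_\pm=|\w\xi^{\pm1/2}f|_0$. Set
\[
Lf=-2\mu^{-1/2}Q(\mu,\sqrt\mu f),\qquad
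\Gamma(f,g)=\mu^{-1/2}Q(\sqrt\mu f,\sqrt\mu g).
\]
We use the following classical facts; see \cite[Chapter 3]{Glassey} and
\cite[Chapter 7]{CIP}. One has $L=\varpi+\cK_1-\cK_2$, where
$\varpi=2\pi|\cdot|*\mu\simeq\w\xi$ and $\cK_1,\cK_2$ are bounded on $L^2$. The
operator $\cK_2$ comes from the gain part $Q^+$ of $Q$. The operator $L$ is
self-adjoint and commutes with $O(3)$. Its kernel has the orthonormal basis
\[
e_0=\frac{|\xi|^2}{\sqrt{15}}\sqrt\mu,\qquad e_i=\xi_i\sqrt\mu\quad(i=1,2,3),\qquad
e_4=\frac{|\xi|^2-5}{\sqrt{10}}\sqrt\mu.
\]
Let $P$ be the orthogonal projection onto the kernel and $f^\perp=f-Pf$. For some
$\la_0>0$,
\begin{equation}\label{gap}
\w{Lf,f}\ge\la_0|f^\perp|_+^2,\qquad P\Gamma(f,g)=0,\qquad
|\Gamma(f,g)|_-\le C_*(|f|_0|g|_++|f|_+|g|_0).
\end{equation}
The last bound holds for the gain and loss parts separately, by the Cauchy--Schwarz
inequality and the change of variables $(v,v_*)\mapsto(v',v_*')$.

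The Burnett functions $A_{ij}=(\xi_i\xi_j-\frac13\dl_{ij}|\xi|^2)\sqrt\mu$ and
$B_i=15^{-1/2}\xi_i(|\xi|^2-5)\sqrt\mu$ are orthogonal to $\ker L$, and
\begin{equation}\label{table}
\xi_ie_0=ce_i+B_i,\qquad\xi_ie_j=c\dl_{ij}e_0+A_{ij},\qquad\xi_ie_4=\sqrt{3/2}\,B_i.
\end{equation}
Let $\hat A_{ij}=L^{-1}A_{ij}$ and $\hat B_i=L^{-1}B_i$, taken in $(\ker L)^\perp$.
Since $L-\varpi$ is bounded, $\w\xi\hat A_{ij}$ and $\w\xi\hat B_i$ belong to $L^2$.
By $O(3)$ invariance, $\w{A_{ij},\hat B_k}=\w{\hat A_{ij},B_k}=0$ and
\begin{equation}\label{iso}
\w{A_{ij},\hat A_{kl}}=d_1\big(\dl_{ik}\dl_{jl}+\dl_{il}\dl_{jk}
-\tfrac23\dl_{ij}\dl_{kl}\big),\qquad\w{B_i,\hat B_j}=d_2\dl_{ij},
\end{equation}
with $d_1,d_2>0$. Without the hats, \eqref{iso} holds with $1$ and $\frac23$ in
place of $d_1$ and $d_2$. We define
\begin{equation}\label{d:def}
d=\tfrac23d_1+\tfrac12d_2.
\end{equation}

Denote the inner product of $\cH^0$ by $(\cdot,\cdot)_0$, and put
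\[
\cC_k(R)=-2\sum_{|\gamma|\le k}
\big(Q(\mu_\ell,\nabla_\ell^\gamma R),\nabla_\ell^\gamma R\big)_0.
\]

\begin{lemma}\label{lem:coll}
Let $N\le k\le N+2$, $|\gamma|\le k$ and $\|U\|_{W^{N+2,\infty}}\le\ell$. Then, for
some $\la>0$,
\begin{gather}
\begin{split}
\|Q(R,\tilde R)\|_{k,-}\le C_*\big(&\|R\|_N\|\tilde R\|_{k,+}+\|R\|_{N,+}\|\tilde R\|_k\\
&+\|\tilde R\|_N\|R\|_{k,+}+\|\tilde R\|_{N,+}\|R\|_k\big),
\end{split}\label{tame}\\
\|\nabla_\ell^\gamma Q(M[U],R)-Q(\mu_\ell,\nabla_\ell^\gamma R)\|_{0,-}
\le C_*\ell\|R\|_{k,+},\label{freeze}\\
\cC_k(R)\ge\max\big\{0,\ 3\la\|R\|_{k,+}^2-C_*\|\Pi R\|_{H^k}^2\big\}.\label{coercive}
\end{gather}
\end{lemma}

\begin{proof}
A dilation in $v$ transfers \eqref{gap} from $\mu$ to $\mu_\ell$, uniformly in
$\ell$. Since $Q$ commutes with translations in $v$, the Leibniz rule holds for
$\nabla_\ell$. We also use the product estimate
\[
\big\||\psi_1||\psi_2|\big\|_{L^2(\R^3)}\le C_*\|\psi_1\|_{H^{j_1}}\|\psi_2\|_{H^{j_2}},
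\qquad j_1,j_2\ge0,\quad j_1+j_2\ge2,
\]
which holds for Hilbert space valued functions. If $|\gamma_1|+|\gamma_2|\le k$ and
$|\gamma_1|\le|\gamma_2|$, then $|\gamma_1|\le N$. Taking $j_1=N-|\gamma_1|$ and
$j_2=k-|\gamma_2|$ gives \eqref{tame}.

The functions $M[U]-\mu_\ell$ and $\nabla_\ell^{\gamma_1}M[U]$, $1\le|\gamma_1|\le k$,
are bounded pointwise by $C_*\ell e^{-|v|^2/3}$. This Gaussian is square integrable
against $\w v/\mu_\ell$, so \eqref{freeze} follows from \eqref{gap}.

Finally, the projection of $\nabla_\ell^\gamma R$ onto the kernel of
$Q(\mu_\ell,\cdot)$ is determined by $\Pi\nabla_\ell^\gamma R$. Integration by parts
in $v$ gives $\|\Pi\nabla_\ell^\gamma R\|_{L^2}\le C_*\|\Pi R\|_{H^k}$. The first
inequality of \eqref{gap} now yields \eqref{coercive}.
\end{proof}

\subsection{Local solutions}

\begin{lemma}\label{lem:local}
If $\ell$ is small, there is $\eta_0>0$ such that \eqref{Boltz} has a unique solution
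on $[0,\ell^2\ka]$ whenever $F^0\ge0$, $F^0-\mu\in\cH^{N+2}$ and
$\|F^0-\mu\|_N\le\eta_0$.
\end{lemma}

\begin{proof}
Write $\varpi_G=2\pi|\cdot|*_vG$ and $\varpi_\ell=\varpi_{\mu_\ell}$. Define
$R\mapsto R^\sharp$ by solving along characteristics
\[
\ka(\p_t+v\cdot\nabla_x)R^\sharp+\varpi_\ell R^\sharp
=\varpi_\ell R+2Q(\mu,R)+Q(R,R),\qquad R^\sharp(0)=F^0-\mu.
\]
The derivatives of $\varpi_\ell$ of positive order are bounded. By \eqref{freeze}
with $U=0$ and the boundedness of $\cK_1,\cK_2$,
\[
\|\varpi_\ell R+2Q(\mu,R)\|_{k,-}\le C_*(\|R\|_k+\ell\|R\|_{k,+}).
\]
On $[0,\ell^2\ka]$ put $[R]_k^2=\sup_t\|R\|_k^2+\ka^{-1}\int\|R\|_{k,+}^2dt$. The
energy estimate for the damped transport equation and \eqref{tame} give, for $k=N$
and $k=N+2$,
\begin{align*}
[R^\sharp]_k&\le C_*\|F^0-\mu\|_k+C_*(\ell+[R]_N)[R]_k,\\
[R^\sharp-\tilde R^\sharp]_N&\le C_*(\ell+[R]_N+[\tilde R]_N)[R-\tilde R]_N,
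\end{align*}
and $R^\sharp$ is continuous with values in $\cH^k$. For small $\ell$ and $\eta_0$,
the map preserves the set where $[R]_k\le2C_*\|F^0-\mu\|_k$ for both values of $k$,
and it contracts $[\cdot]_N$. Its fixed point gives $F=\mu+R$. The difference
estimate on short intervals gives uniqueness.

It remains to show that $H=\max(-F,0)\le|R|$ vanishes. The difference $F-\mu_\ell$
is $O(\ell+\eta_0)$ in $L_x^\infty L^2_v(\mu_\ell^{-1})$, so
$\varpi_F\ge\varpi_\ell/2$. Hence
\[
\ka(\p_t+v\cdot\nabla_x)H+\tfrac12\varpi_\ell H
\le2Q^+(\mu_\ell,H)+2Q^+(|F-\mu_\ell|,H).
\]
Multiply by $H/\mu_\ell$, integrate, and use \eqref{gap} and the boundedness of
$\cK_2$. The term $C_*(\ell+\eta_0)\|H\|_{0,+}^2$ is absorbed on the left, and we get
$\ka\frac d{dt}\|H\|_0^2\ls(1+\|R\|_{N,+}^2)\|H\|_0^2$. Thus $H=0$.
\end{proof}

\subsection{The vector fields and the energies}

For $U=(\sigma,u)$ and $V=(\sigma',u')$ put
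\[
\cA U=c(\dive u,\nabla\sigma),\qquad
\cN(U,V)=-\big(u\cdot\nabla\sigma'+\tfrac13\sigma\dive u',\
u\cdot\nabla u'+\tfrac13\sigma\nabla\sigma'\big).
\]
Then \eqref{wave} reads $(\p_t+\cA-\nu\Delta)U=\cN(U,U)$. By the standard theory of
semilinear parabolic systems, it has a unique local smooth solution. This solution is
Schwartz in $x$, and it continues as long as its $H^3$ norm is bounded. The vorticity
solves the linear equation $(\p_t-\nu\Delta)\curl u=\curl(u\times\curl u)$, so
$\curl u\equiv0$.

Let $r=|x|$, $\Omega_{ij}=x_i\p_j-x_j\p_i$ and $\cS=t\p_t+x\cdot\nabla$. The rotation
$\tilde\Omega_{ij}$ acts on $\sigma$ as $\Omega_{ij}$, and on $u$ by
$(\tilde\Omega_{ij}u)_k=\Omega_{ij}u_k+\dl_{ik}u_j-\dl_{jk}u_i$. We write $Z^a$ for
any product of $|a|$ operators from $\{\p_i,\tilde\Omega_{ij},\cS\}$. They all
preserve the condition $\curl u=0$. Since $(\cS+1)\p=\p\cS$ and
$(\cS+1)\Delta=\Delta(\cS-1)$, induction gives
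\begin{equation}\label{commuted}
(\p_t+\cA-\nu\Delta)Z^aU=\cN^a+\nu\sum_{|b|<|a|}C^a_b\Delta Z^bU,\qquad
\cN^a=\sum_{|b|+|b'|=|a|}C^a_{bb'}\cN(Z^bU,Z^{b'}U).
\end{equation}
The only term with $|b'|=|a|$ is $\cN(U,Z^aU)$. We fix $n=N+2$ and $m=n+4\le2n$, and
define
\[
E_k(t)=\sum_{|a|\le k}\|Z^aU\|_{L^2},\qquad
\cX_k(t)=\sum_{|a|\le k}\|\nabla Z^aU\|_{L^2},\qquad
p(t)=\sum_{|a|\le n}\|Z^aU\|_{L^\infty}.
\]
Note that $E_m(0)\ls\ve$.

\section{Estimates of the viscous sound wave}\label{sect3}

In this section $\|\cdot\|$ is the norm of $L^2(\R^3)$.

\subsection{The weighted and pointwise estimates}

\begin{lemma}\label{lem:energy}
For $t_1\le t$ in the interval of existence of $U$,
\begin{equation}\label{energyU}
E_m^2(t)+\ka\int_{t_1}^t\cX_m^2\,dt'\le CE_m^2(t_1)\exp\Big(C\int_{t_1}^tp\,dt'\Big).
\end{equation}
\end{lemma}

\begin{proof}
Pair \eqref{commuted} with $Z^aU$, $|a|\le m$. The first order operator
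$\cN(U,\cdot)$ has symmetric coefficients, so $\cN(U,Z^aU)$ contributes
$O(pE_m^2)$ after an integration by parts. In every other term of $\cN^a$ we have
$|b'|<m$, and either $|b|\le n$ or $|b'|+1\le n$. Therefore
\[
\frac d{dt}\|Z^aU\|^2+\nu\|\nabla Z^aU\|^2
\le CpE_m^2+C\nu\sum_{|b|<|a|}\|\nabla Z^bU\|^2.
\]
Multiply by $\varrho^{|a|}$, with $\varrho$ a small constant, and sum over $a$. The
last term is absorbed, and Gronwall's inequality gives \eqref{energyU}.
\end{proof}

\begin{lemma}[Weighted $\dot H^1_x$ estimate]\label{lem:linear}
Let $V=(\sigma,u)$ be smooth and Schwartz in $x$, with $\curl u=0$ and
$(\p_t+\cA-\nu\Delta)V=H$. Then
\begin{equation}\label{linear}
\|(r-ct)\nabla V\|+(\nu t)^{1/2}\|\nabla V\|+\nu t\|\Delta V\|
\ls\sum_{|a|\le1}\|Z^aV\|+t\|H\|.
\end{equation}
\end{lemma}

\begin{proof}
Put $Y=(y_0,y)=x\cdot\nabla V-t\cA V$, so that $Y+\nu t\Delta V=\cS V-tH$. We have
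$\int\cA V\cdot\Delta V=0$ and
$\int(x\cdot\nabla V)\cdot\Delta V=\frac12\|\nabla V\|^2$. Hence
\begin{equation}\label{pyth}
\|Y\|^2+\nu t\|\nabla V\|^2+\nu^2t^2\|\Delta V\|^2=\|\cS V-tH\|^2.
\end{equation}
Since $\curl u=0$, we have $x\cdot\nabla u_i=x_i\dive u+\Omega_{ji}u_j$. This gives
\begin{align*}
(r^2-c^2t^2)\p_i\sigma&=x_iy_0+cty_i+x_j\Omega_{ji}\sigma-ct\,\Omega_{ji}u_j,\\
(r^2-c^2t^2)\dive u&=cty_0+x\cdot y-x_i\Omega_{ji}u_j.
\end{align*}
Dividing by $r+ct$, we find $|r-ct|(|\nabla\sigma|+|\dive u|)\ls|Y|+|\Omega V|$.
Finally $|\nabla u|^2=\p_iu_j\p_ju_i$, and two integrations by parts give
\[
\|(r-ct)\nabla u\|^2\le\|(r-ct)\dive u\|^2+C\|u\|\,\|(r-ct)\nabla u\|.
\]
Together with \eqref{pyth}, these bounds prove \eqref{linear}.
\end{proof}

\begin{lemma}[Pointwise decay]\label{lem:decay}
At any time at which $E_{m-1}(t)$ is below a sufficiently small constant,
\begin{equation}\label{decay}
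p(t)\ls\w t^{-1}\w{\ka t}^{-1/4}E_{m-1}(t).
\end{equation}
\end{lemma}

\begin{proof}
For $t\le1$ this is the Sobolev inequality, so let $t\ge1$. Placing the factor with
fewer derivatives in $L^\infty$, we have $\|\cN^a\|\ls pE_{m-1}$ for $|a|\le m-2$,
and $\|\nabla\cN^a\|\ls p\cX_{n+1}$ for $|a|\le n$. Apply Lemma~\ref{lem:linear} to
$Z^aU$ and to $\p_jZ^aU$. The viscous terms on the right of \eqref{commuted} are
controlled, by induction on $|a|$, by the third term of \eqref{linear}. We obtain
\begin{align}
\sum_{|a|\le m-2}\|(r-ct)\nabla Z^aU\|+(\nu t)^{1/2}\cX_{m-2}
&\ls(1+tp)E_{m-1},\label{w1}\\
\sum_{|a|\le n}\|(r-ct)\nabla^2Z^aU\|&\ls(1+tp)\cX_{n+1}.\label{w2}
\end{align}

Let $V=Z^aU$ with $|a|\le n$. The Sobolev inequality on $\Sp^2$ and an integration in
$r$ give
\[
r^2|V|^2\ls\sum_{|b|\le2}\|\Omega^bV\|\,\|\nabla\Omega^bV\|\ls E_{m-1}\cX_{m-2}.
\]
We use this for $r\ge ct/4$. For the remaining region, let $\chi$ be a smooth
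function of $r/(ct)$ which equals $1$ for $r\le ct/4$ and vanishes for $r\ge ct/2$.
By \eqref{w1}, \eqref{w2} and Hardy's inequality,
\begin{align*}
t\|\nabla(\chi V)\|&\ls\|(r-ct)\nabla V\|+\|V\|\ls(1+tp)E_{m-1},\\
t\|\nabla^2(\chi V)\|&\ls\|(r-ct)\nabla^2V\|+\|\nabla V\|+\|V/r\|\ls(1+tp)\cX_{m-2}.
\end{align*}
Since $\|\psi\|_{L^\infty}^2\ls\|\nabla\psi\|\|\nabla^2\psi\|$, the two regions
together give
\begin{equation}\label{tp}
tp\ls(1+tp)(E_{m-1}\cX_{m-2})^{1/2}.
\end{equation}
As $\cX_{m-2}\ls E_{m-1}$ is small, it follows that $tp\le1$. Then \eqref{w1} shows
$\cX_{m-2}\ls\w{\ka t}^{-1/2}E_{m-1}$, and \eqref{tp} becomes \eqref{decay}.
\end{proof}

Put $J(t_1)=1+\int_{t_1}^\infty\w t^{-1}\w{\ka t}^{-1/4}dt$. For $0<\ve\le1$,
\begin{equation}\label{J}
J(0)\ls\log(e/\ka),\qquad J(\ve/\ka)\ls\log(e/\ve).
\end{equation}

\begin{corollary}\label{cor:continue}
If $U$ exists on $[0,t_1]$ and $E_m(t_1)J(t_1)$ is sufficiently small, then $U$ is
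global, and
\[
\sup_{t\ge t_1}E_m^2+\ka\int_{t_1}^\infty\cX_m^2\,dt\ls E_m^2(t_1),\qquad
\int_{t_1}^\infty p\,dt\ls E_m(t_1)J(t_1).
\]
\end{corollary}

\begin{proof}
As long as $\int_{t_1}^tp\le1$, Lemma~\ref{lem:energy} gives $E_m(t)\ls E_m(t_1)$.
Lemma~\ref{lem:decay} then gives $\int_{t_1}^tp\le CE_m(t_1)J(t_1)\le\frac12$. The
claim follows by continuity.
\end{proof}

\subsection{Estimates below the shock time}

Here $U^0=\ve(\tilde\sigma,\nabla\tilde\phi)$, the profile is supported in
$r\le r_0$, and $\tau_1<\tau_*$ is fixed. Constants may depend on the profile and on
$\tau_1$. Let $\Phi(\tau,q,\omega)$ solve
\[
\p_\tau\Phi+\frac2{3c}(\p_q\Phi)^2=0,\qquad\Phi(0)=\Phi_0.
\]
Then $W=\p_q\Phi$ solves the Burgers equation
\begin{equation}\label{Burgers}
\p_\tau W+\frac4{3c}W\p_qW=0.
\end{equation}
By the method of characteristics, $\Phi$ is smooth for $\tau<\tau_*$ and supported in
$|q|\le r_0$. From now on $q=r-ct$, $\omega=x/r$ and $\tau=\ve\log t$.

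\begin{lemma}\label{lem:approx}
For small $\ve$ there is a smooth $\bar U=(\bar\sigma,\bar u)$ on
$[0,e^{\tau_1/\ve}]\times\R^3$, supported in $|q|\le r_0$, such that
$\|\bar U(0)-U^0\|\ls\ve^2$, $|Z^a\bar U|\ls\ve\w t^{-1}$ for $|a|\le m$, and
\begin{equation}\label{residual}
\big\|(\p_t+\cA)\bar U-\cN(\bar U,\bar U)\big\|\ls\ve^2\w t^{-2}\log(2+t).
\end{equation}
For large $t$, $\Delta\bar\sigma=\ve r^{-1}\p_q^2W+O(\ve t^{-2})$.
\end{lemma}

\begin{proof}
Let $\varphi$ solve $\varphi_{tt}=c^2\Delta\varphi$ with data
$(\tilde\phi,-c\tilde\sigma)$. It is supported in $|q|\le r_0$. By Friedlander's
theorem \cite[Section 6.2]{Hormander}, for $r\ge2r_0$ the function $r\varphi$ is
smooth in $(q,\omega,1/r)$ up to $1/r=0$, where it equals $\Phi_0$. Let
$T_0=2+3r_0$, and let $\zeta(t)$ be smooth, with $\zeta=0$ for $t\le T_0$ and
$\zeta=1$ for $t\ge2T_0$. Put
\[
\phi=\ve\varphi+\ve\zeta(t)r^{-1}\big(\Phi(\tau,q,\omega)-\Phi_0(q,\omega)\big),
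\qquad\bar u=\nabla\phi.
\]
Let $\bar\sigma$ be the small root of
$c\bar\sigma+\frac16\bar\sigma^2=-\phi_t-\frac12|\nabla\phi|^2$. Then
$\bar U(0)=U^0+O(\ve^2)$. For $t\ge2T_0$, $r\phi/\ve$ is a smooth function of
$(\tau,q,\omega,1/r)$ which equals $\Phi$ at $1/r=0$. Since $\cS q=q$ and
$\cS\tau=\ve$, the bounds on $Z^a\bar U$ and the formula for $\Delta\bar\sigma$
follow.

The velocity component of the residual in \eqref{residual} vanishes by the definition
of $\bar\sigma$. The first component, multiplied by $-(c+\bar\sigma/3)$, equals
\begin{equation}\label{potential}
\phi_{tt}-c^2\Delta\phi+2\nabla\phi\cdot\nabla\phi_t+\tfrac23\phi_t\Delta\phi
+O(\ve^3\w t^{-3}).
\end{equation}
The function $\Phi-\Phi_0$ and its derivatives in $(q,\omega)$ are $O(\ve\log t)$.
Thus \eqref{potential} is $O(\ve^2)$ for $t\le2T_0$. For $t\ge2T_0$,
\begin{align*}
\phi_{tt}-c^2\Delta\phi&=-\frac{2c\ve^2}{rt}\p_\tau W+O(\ve^2t^{-3}\log t),\\
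2\nabla\phi\cdot\nabla\phi_t+\tfrac23\phi_t\Delta\phi
&=-\frac{8c\ve^2}{3r^2}W\p_qW+O(\ve^2t^{-3}).
\end{align*}
Since $r=ct+O(1)$, the main terms cancel up to $O(\ve^2t^{-3})$ by \eqref{Burgers}.
The support has volume $O(\w t^2)$, and \eqref{residual} follows.
\end{proof}

\begin{lemma}\label{lem:shock}
Let $T_1=\min\{e^{\tau_1/\ve},\ve/\ka\}$. If $\ve$ is small, then $U$ exists on
$[0,T_1]$, and
\[
\sup_{[0,T_1]}E_m^2+\ka\int_0^{T_1}\cX_m^2\,dt\ls\ve^2,\qquad
\int_0^{T_1}p\,dt\ls1,\qquad
\sup_{[0,T_1]}\|U-\bar U\|_{H^{m-1}}\ls\ve^{1+1/m}.
\]
\end{lemma}

\begin{proof}
Assume that $E_m\le K\ve$ on $[0,T]$, where $T\le T_1$. The constant $K$ will be
chosen below, and $\ve$ is small in terms of $K$. Only the constants $C_K$ depend on
$K$. By Lemma~\ref{lem:decay}, $\int_0^Tp\le C_K$.

The difference $V=U-\bar U$ satisfies
\[
(\p_t+\cA-\nu\Delta)V=\cN(U,V)+\cN(V,\bar U)+\bar H.
\]
By \eqref{residual}, $\int_0^T\|\bar H\|\,dt\ls\ve^2+\ka\ve T\ls\ve^2$. The $L^2$
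energy estimate gives
\[
\frac d{dt}\|V\|\ls(p+\ve\w t^{-1})\|V\|+\|\bar H\|.
\]
Put $\cV_j=\sum_{|a|\le j}\sup_{[0,T]}\|Z^aV\|$. We conclude that $\cV_0\le C_K\ve^2$,
and we also know that $\cV_m\le C_K\ve$.

We interpolate between these two bounds. For each vector field $Z$, the operators
$e^{-zZ}$, $0\le z\le1$, are uniformly bounded on $L^\infty([0,T];L^2)$. Indeed, they
are translations, rotations, or the dilations $V\mapsto V(e^{-z}t,e^{-z}x)$. Taylor's
formula in $z$ gives $\cV_j\ls z^{-1}\cV_{j-1}+z\cV_{j+1}$ for $0<z\le1$. Hence
$\cV_j^2\ls\cV_{j-1}\cV_{j+1}$, and
\[
\cV_{m-1}\ls\cV_0^{1/m}\cV_m^{1-1/m}\le C_K\ve^{1+1/m}\le\ve.
\]
Since $\|Z^a\bar U\|\ls\ve$, we get $E_{m-1}\le C\ve$ with $C$ independent of $K$.
Lemma~\ref{lem:decay} now gives $\int_0^Tp\le C$. Lemma~\ref{lem:energy} then gives
$E_m\le C'\ve$ and the bound on $\cX_m$, again with constants independent of $K$.
Taking $K=2C'$ closes the continuity argument.
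\end{proof}

\section{Energy estimates of the kinetic remainder}\label{sect4}

In this section $U$ solves \eqref{wave} on $[0,T]$ and satisfies
\begin{equation}\label{background}
\sup_{[0,T]}E_m^2+\ka\int_0^T\cX_m^2\,dt\le\bve^2,\qquad\int_0^Tp\,dt\le\Lambda.
\end{equation}
In particular $p\ls\bve$. For a solution $F$ of \eqref{Boltz}, put $M=M[U]$ and
$R=F-M$. Then
\begin{equation}\label{R:eqn}
(\p_t+v\cdot\nabla_x)R=\frac1\ka\big(2Q(M,R)+Q(R,R)\big)-\Sigma,\qquad
\Sigma=(\p_t+v\cdot\nabla_x)M,
\end{equation}
and $\|\Sigma\|_{N+2}\ls\bve$. We work under the bootstrap assumption
\begin{equation}\label{boot}
\bve\le\eta,\qquad\|R(t)\|_N\le\eta,
\end{equation}
where $\eta$ is a small constant chosen after $\ell$.

\subsection{The good unknown $f$}

Define $g(t,x,\xi)$ by
\[
R(t,x,u+s\xi)=\sqrt{\mu(\xi)}\,g(t,x,\xi).
\]
For functions of $(x,\xi)$ we write $H^k$ for $H_x^kL_\xi^2$, and $H^k_\pm$ when
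$|\cdot|_0$ is replaced by $|\cdot|_\pm$. If $\eta\ll\ell$, then
$\w\xi^j/\mu(\xi)\le C_j/\mu_\ell(u+s\xi)$ for every $j$. The chain rule therefore
gives
\begin{equation}\label{compare}
\sum_{|\alpha|+|\beta|\le N}\|\w\xi^3\p_x^\alpha\p_\xi^\beta g\|_{L^2}\ls\|R\|_N,
\qquad\|\Pi R\|_{H^N}\ls\|g\|_{H^N}.
\end{equation}

Let $D_t=\p_t+(u+s\xi)\cdot\nabla_x$, at fixed $\xi$, and let
$g_0=\sigma e_0+u_ie_i$. In the new variables,
\[
\p_t+v\cdot\nabla_x=D_t-s^{-1}(D_tu+\xi D_ts)\cdot\nabla_\xi.
\]
Since $M=\mu(\xi)$, we get $\Sigma=\sqrt\mu\,s^{-1}D_tg_0$. By \eqref{table} and
$cs=c+\sigma/3$, the system \eqref{wave} is exactly
$(\p_t+u\cdot\nabla_x)g_0+sP(\xi\cdot\nabla_xg_0)=\nu\Delta g_0$. Hence
\begin{equation}\label{Sigma}
\Sigma=\sqrt{\mu(\xi)}\,\Big(\frac\nu s\Delta g_0+A_{ij}\p_iu_j+B_i\p_i\sigma\Big).
\end{equation}
The change of variable multiplies the collision operator by $s^4$. Thus
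\begin{equation}\label{g:eqn}
(\p_t+\xi\cdot\nabla_x)g+\frac{s^4}\ka Lg
=\frac{s^4}\ka\Gamma(g,g)+\cT g-\frac\nu s\Delta g_0-A_{ij}\p_iu_j-B_i\p_i\sigma,
\end{equation}
where
\[
\cT=-\big(u+(s-1)\xi\big)\cdot\nabla_x
+s^{-1}(D_tu+\xi D_ts)\cdot\big(\nabla_\xi-\tfrac12\xi\big).
\]

We now introduce the corrector, which is linear in $U$, and the good unknown:
\begin{equation}\label{good}
\begin{split}
h[U]&=-\hat A_{ij}\p_iu_j-\hat B_i\p_i\sigma
+\frac1c\Big((d-d_2)e_0-\sqrt{3/2}\,d_2e_4\Big)\dive u,\\
f&=g-\ka s^{-4}h[U].
\end{split}
\end{equation}

\begin{lemma}\label{lem:good}
The function $f$ satisfies
\begin{equation}\label{f:eqn}
(\p_t+\xi\cdot\nabla_x)f+\frac{s^4}\ka Lf
=\frac{s^4}\ka\Gamma(g,g)+\cT g-\ka\big(\Theta_1+\nu\Delta h[U]+\Theta_2\big),
\end{equation}
where $P\Theta_1=0$. Under \eqref{background} and \eqref{boot},
\begin{gather}
\|\Theta_1\|_{H^N}+\|h[U]\|_{H_+^{N+2}}\ls\min\{\cX_m,\bve\},\qquad
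\|\Theta_2\|_{H^N}\ls p\bve,\label{sources}\\
\|\cT g\|_{H^{N-1}}\ls p\|R\|_N,\qquad
|(\cT g,f)_{H^N}|\ls p\big(\|R\|_N^2+\ka^2\bve^2\big).\label{T:est}
\end{gather}
\end{lemma}

\begin{proof}
Insert \eqref{good} into \eqref{g:eqn}. Since $Lh[U]=-A_{ij}\p_iu_j-B_i\p_i\sigma$ and
$\p_tU=-\cA U+\nu\Delta U+\cN(U,U)$, we obtain \eqref{f:eqn} with
\begin{align*}
\Theta_1&=d\Delta g_0-h[\cA U]+\xi\cdot\nabla_xh[U],\\
\Theta_2&=d(s^{-1}-1)\Delta g_0+h[\cN(U,U)]
+(\p_t+\xi\cdot\nabla_x)\big((s^{-4}-1)h[U]\big).
\end{align*}
From \eqref{table}, \eqref{iso} and $\nabla\dive u=\Delta u$ we compute
\begin{align*}
Ph[\cA U]&=\big((d-d_2)e_0-\sqrt{3/2}\,d_2e_4\big)\Delta\sigma,\\
P(\xi\cdot\nabla_xh[U])&=-d_2\big(e_0+\sqrt{3/2}\,e_4\big)\Delta\sigma
+\big(d-d_2-\tfrac43d_1\big)e_i\Delta u_i.
\end{align*}
Hence $P\Theta_1=(2d-d_2-\frac43d_1)e_i\Delta u_i$, which vanishes by \eqref{d:def}.

The functions $h[U]$ and $\Theta_1$ are linear in $\nabla U$ and $\nabla^2U$,
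respectively. Once $\p_tU$ is eliminated, every term of $\Theta_2$ is at least
quadratic in $U$ and contains at most three derivatives. As
$\w\xi\hat A_{ij},\w\xi\hat B_i\in L^2$, this proves \eqref{sources}.

The operator $\cT$ has first order in $(x,\xi)$. Its coefficients are polynomials in
$\xi$ of degree at most three, whose coefficients are $O(p)$ in $W^{N,\infty}$. So
\eqref{compare} gives the first bound of \eqref{T:est}. It also gives
$|(\cT g,g)_{H^N}|\ls p\|R\|_N^2$: we integrate by parts in
$(\cT\p_x^\alpha g,\p_x^\alpha g)$, while $[\p_x^\alpha,\cT]g$ contains at most $N$
derivatives of $g$. Finally, moving one $x$ derivative onto the corrector,
\[
|(\cT g,f-g)_{H^N}|\ls\|\cT g\|_{H^{N-1}}\|f-g\|_{H^{N+1}}\ls p\|R\|_N\,\ka\bve.
\qedhere
\]
\end{proof}

\subsection{The strong norm and the initial layer}

\begin{lemma}\label{lem:strong}
Let $\ell$ and then $\eta$ be small, and assume \eqref{background} and \eqref{boot}
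up to time $t$. Then for $N\le k\le N+2$ and $0\le t'\le t$,
\begin{align}
\|R(t)\|_k&\ls e^{-\la(t-t')/\ka}\|R(t')\|_k+\sup_{[t',t]}\|\Pi R\|_{H^k}+\ka\bve,
\label{relax}\\
\|R(t)\|_k&\ls e^{\la t/(4\ka)}\big(\|R(0)\|_k+\ka\bve\big).\label{crude}
\end{align}
\end{lemma}

\begin{proof}
Take the $\cH^k$ inner product of \eqref{R:eqn} with $R$. The commutator
$[\nabla_\ell^\gamma,v\cdot\nabla_x]R$ is bounded in $\cH^0$ by $C_*\ell\|R\|_k$. By
\eqref{tame}, \eqref{freeze} and Young's inequality,
\[
\frac\ka2\frac d{dt}\|R\|_k^2+\cC_k(R)\le C_*\ell\|R\|_{k,+}^2+CG_k,\qquad
G_k=\|R\|_{N,+}^2\|R\|_k^2+\ka^2\bve^2.
\]
By \eqref{coercive}, for every $\theta\in[0,1]$ we have
$\cC_k(R)\ge\theta(3\la\|R\|_{k,+}^2-C_*\|\Pi R\|_{H^k}^2)$. We use this first with
$\theta=1$. We use it a second time with $\theta=C_*\ell/(3\la)$, together with
$\|\Pi R\|_{H^k}\le C_*\|R\|_k$. For small $\ell$, which we now fix, the results are
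\begin{align}
\frac\ka2\frac d{dt}\|R\|_k^2+2\la\|R\|_{k,+}^2&\le C\|\Pi R\|_{H^k}^2+CG_k,\label{s1}\\
\frac\ka2\frac d{dt}\|R\|_k^2&\le\frac\la8\|R\|_k^2+CG_k.\label{s2}
\end{align}
For $k=N$, the first term of $G_N$ is absorbed in \eqref{s1}, by \eqref{boot}.
Integrating over any subinterval $[t_1,t_2]$, we get
\[
\frac1\ka\int_{t_1}^{t_2}\|R\|_{N,+}^2\,dt\le C\eta^2\Big(1+\frac{t_2-t_1}\ka\Big).
\]
For small $\eta$, the first term of $G_k$ therefore contributes at most the factor
$2e^{\la(t_2-t_1)/(4\ka)}$ in Gronwall's inequality for $\|R\|_k^2$. Now \eqref{s1}
gives \eqref{relax}, and \eqref{s2} gives \eqref{crude}.
\end{proof}

\begin{lemma}\label{lem:layer}
Let $t_0=\la^{-1}\ka\log(1/\ka)$. If \eqref{background} and \eqref{boot} hold up to a
time $t\le t_0$, then
\begin{equation}\label{layer}
\|R(t)\|_N\ls\dl e^{-\la t/\ka}+(\dl+\bve)\ka.
\end{equation}
\end{lemma}

\begin{proof}
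The last two terms of \eqref{Sigma} have no fluid moments, so
$\|\Pi\Sigma\|_{H^{N+1}}\ls\ka\bve$. Since $\Pi Q=0$ and $t_0\ls\ka^{3/4}$, equation
\eqref{R:eqn} gives
\begin{equation}\label{moments}
\|\Pi R(t)\|_{H^k}\ls\|\Pi R(0)\|_{H^k}+\int_0^t\|R\|_{k+1}\,dt'+\ka\bve,
\qquad k=N,\ N+1.
\end{equation}
By \eqref{sizes} and interpolation, $\|\Pi R(0)\|_{H^{N+1}}\ls\dl\ka^{1/2}$.

From \eqref{crude} we have $\|R\|_{N+2}\ls(\dl+\bve)\ka^{-1/4}$. Then \eqref{moments}
and \eqref{relax} with $k=N+1$ give
\[
\|R(t)\|_{N+1}\ls\dl e^{-\la t/\ka}+(\dl+\bve)\ka^{1/2}.
\]
Inserting this into \eqref{moments} with $k=N$, we find
$\|\Pi R\|_{H^N}\ls(\dl+\bve)\ka$. Now \eqref{relax} with $k=N$ proves \eqref{layer}.
\end{proof}

\subsection{Energy estimates of $f$}

The dissipation of the fluid part is recovered by the thirteen moment argument of
\cite{Kawashima,Guo04}. We include the form that we need.

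\begin{lemma}\label{lem:macro}
There are a quadratic form $\cJ$, with $|\cJ(f)|\ls\|f\|_{H^N}^2$, and a constant
$\la_1>0$ such that $(\p_t+\xi\cdot\nabla_x)f=\Xi$ implies
\[
\frac d{dt}\cJ(f)+\la_1\|\nabla_xPf\|_{H^{N-1}}^2
\ls\|f^\perp\|_{H^N}^2+\|\Xi\|_{H_-^{N-1}}^2.
\]
\end{lemma}

\begin{proof}
Let $f_0,\dots,f_4$ be the coordinates of $Pf$ in the basis $e_0,\dots,e_4$. Put
\[
w=(f_1,f_2,f_3),\quad\vartheta=f_0+\sqrt{3/2}\,f_4,\quad
a_{ij}=\w{f^\perp,A_{ij}},\quad b_i=\w{f^\perp,B_i}.
\]
Let $\mathfrak e=\|f^\perp\|_{H^N}+\|\Xi\|_{H^{N-1}_-}$. We test the equation against
$e_0,\dots,e_4,A_{ij},B_i$ and use \eqref{table}. This shows that each of
\begin{gather*}
\p_tf_0+c\dive w,\qquad\p_tw+c\nabla f_0,\qquad\p_tf_4,\\
\p_ta_{ij}+\p_iw_j+\p_jw_i-\tfrac23\dl_{ij}\dive w,\qquad
\p_tb_i+\tfrac23\p_i\vartheta
\end{gather*}
is $O(\mathfrak e)$ in $H^{N-1}$. With inner products and norms in $H^{N-1}$, set
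\[
\cJ=(a_{ij},\p_iw_j)+(b_i,\p_i\vartheta)+\frac1{3c}(w,\nabla f_0).
\]
Differentiate, and integrate by parts in $x$ whenever $\p_t$ falls on the second
factor. The two terms $\pm\frac13\|\dive w\|^2$ cancel, and
\[
\frac d{dt}\cJ+\|\nabla w\|^2+\tfrac23\|\nabla\vartheta\|^2+\tfrac13\|\nabla f_0\|^2
\ls\mathfrak e\,(\|\nabla_xPf\|+\mathfrak e).
\]
Since $(w,\vartheta,f_0)$ determines $Pf$, Young's inequality finishes the proof.
\end{proof}

Define the dissipation
\[
\cD=\frac1\ka\|f^\perp\|_{H^N_+}^2+\ka\|\nabla_xPf\|_{H^{N-1}}^2.
\]
By \eqref{good} and \eqref{sources},
\begin{equation}\label{gradg}
\ka\|\nabla_xg\|_{H_+^{N-1}}^2\ls\cD+\ka^3\cX_m^2.
\end{equation}

\begin{lemma}\label{lem:f}
If $\eta$ is small, there are $\cE\simeq\|f\|_{H^N}^2$ and $\la_2>0$ such that,
whenever $\bve\le\eta$ and $\|R\|_N\le\eta\ka$,
\begin{equation}\label{f:energy}
\frac d{dt}\cE+\la_2\cD\ls\ka^3\cX_m^2+p\big(\|R\|_N^2+\ka^2\bve^2\big).
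\end{equation}
\end{lemma}

\begin{proof}
Write $\mathcal B$ for the right side of \eqref{f:energy}. For
$|\alpha|+|\beta|\le N$ we have
\[
\big\||\p_x^\alpha g|_0\,|\p_x^\beta g|_+\big\|_{L_x^2}
\ls\|g\|_{H^N}\|\nabla_xg\|_{H_+^{N-1}}.
\]
For $\beta=0$ this follows from $\|\psi\|_{L^\infty}\ls\|\nabla\psi\|_{H^1}$, and for
$\beta\ne0$ from the product estimate in the proof of Lemma~\ref{lem:coll}. Hence
\eqref{gap}, \eqref{compare} and \eqref{gradg} give
\begin{equation}\label{Gamma:est}
\frac1\ka\|s^4\Gamma(g,g)\|_{H^N_-}\ls\eta\ka^{-1/2}(\cD+\ka^3\cX_m^2)^{1/2}.
\end{equation}

Take the $H^N$ inner product of \eqref{f:eqn} with $f$. The projection $P$ commutes
with $\p_x$ and with multiplication by $s^4$. Therefore
\[
(s^4Lf,f)_{H^N}=(s^4Lf^\perp,f^\perp)_{H^N}\ge(\la_0-C\bve)\|f^\perp\|_{H^N_+}^2.
\]
The terms $s^4\Gamma(g,g)$ and $\Theta_1$ are paired only with $f^\perp$, and
$\|f^\perp\|_{H^N_+}\le(\ka\cD)^{1/2}$. In the term $\ka\nu\Delta h[U]$ we move one
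derivative onto $f$, and use $\|\nabla_xf\|_{H^{N-1}}\ls(\cD/\ka)^{1/2}$. Thus
\[
\ka\big|(\Theta_1+\nu\Delta h[U],f)_{H^N}\big|\ls\ka^{3/2}\cX_m\cD^{1/2}.
\]
Since $\|f\|_{H^N}\ls\|R\|_N+\ka\bve$, Lemma~\ref{lem:good} shows that $\cT g$ and
$\ka\Theta_2$ contribute $O(\mathcal B)$. We arrive at
\begin{equation}\label{micro}
\frac d{dt}\|f\|_{H^N}^2+\frac{\la_0}\ka\|f^\perp\|_{H^N_+}^2
\ls\eta\cD+(\mathcal B\cD)^{1/2}+\mathcal B.
\end{equation}

Next apply Lemma~\ref{lem:macro} to \eqref{f:eqn} and multiply by $\ka$. By
\eqref{sources}, \eqref{T:est} and \eqref{Gamma:est},
\begin{equation}\label{macro}
\ka\frac d{dt}\cJ(f)+\la_1\ka\|\nabla_xPf\|_{H^{N-1}}^2
\ls\frac1\ka\|f^\perp\|_{H^N_+}^2+\eta^2\cD+\mathcal B.
\end{equation}
Let $\cE=\|f\|_{H^N}^2+\varrho\ka\cJ(f)$, with $\varrho$ a small constant independent
of $\eta$. Add $\varrho$ times \eqref{macro} to \eqref{micro}, take $\eta$ small, and
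use Young's inequality. This gives \eqref{f:energy}.
\end{proof}

\begin{corollary}\label{cor:stability}
There are $\eta_1,C_0>0$, depending only on $N$, with the following property. If
\eqref{background} holds and $(\bve+\dl)e^{C_0\Lambda}\le\eta_1$, then \eqref{Boltz}
has a unique solution on $[0,T]$, and
\begin{equation}\label{stability}
\|R(t)\|_N\ls\dl e^{-\la t/\ka}+e^{C_0\Lambda}(\bve+\dl)\ka.
\end{equation}
If $T\ge t_0$, then also $\int_{t_0}^T\cD\,dt\ls(1+\Lambda)\ka^2$.
\end{corollary}

\begin{proof}
We have $\|F-\mu\|_N\le\|R\|_N+C\bve$. So for small $\eta$, Lemma~\ref{lem:local}
continues the solution as long as \eqref{boot} holds. If $\eta_1\ll\eta$, then
Lemma~\ref{lem:layer} improves \eqref{boot} on $[0,\min\{t_0,T\}]$ and proves
\eqref{stability} there. If $T\ge t_0$, it also gives
$\|R(t_0)\|_N\ls(\bve+\dl)\ka$.

Suppose that $\|R\|_N\le\eta\ka$ on $[t_0,t]$, and put
$\mathcal Y(t)=\sup_{[t_0,t]}\|R\|_N^2+\ka^2\bve^2$. By \eqref{relax},
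\eqref{compare} and \eqref{good},
\[
\mathcal Y(t)\ls(\bve+\dl)^2\ka^2+\sup_{[t_0,t]}\cE,\qquad
\cE(t_0)\ls(\bve+\dl)^2\ka^2.
\]
By \eqref{background}, $\ka^3\int\cX_m^2\le\ka^2\bve^2$. Integrating
\eqref{f:energy}, we therefore get
\[
\mathcal Y(t)+\int_{t_0}^t\cD\,dt'\ls(\bve+\dl)^2\ka^2+\int_{t_0}^tp\,\mathcal Y\,dt'.
\]
Gronwall's inequality gives $\mathcal Y^{1/2}\le Ce^{C_0\Lambda}(\bve+\dl)\ka$. This
is at most $\eta\ka/2$ if $\eta_1$ is small. Both conclusions follow by continuity.
\end{proof}

\section{Proofs of Theorems \ref{thm:global} and \ref{thm:sharp}}\label{sect5}

\begin{proof}[Proof of Theorem~\ref{thm:global}]
By \eqref{J}, Corollary~\ref{cor:continue} applies with $t_1=0$. Hence $U$ is global,
and \eqref{background} holds for every $T$ with $\bve=C\ve$ and
$\Lambda=C\ve\log(e/\ka)\le1$. Lemma~\ref{lem:decay} gives \eqref{main:U}.
Corollary~\ref{cor:stability} gives the global solution $F$ and \eqref{main:F}.

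For the last assertion we fix $\ka$ and let constants depend on it. The function
$z(t)=\|F(t)-\mu\|_{L_x^\infty L^1_v}$ satisfies $z\ls p+\|\nabla_xg\|_{H^1}$. By
\eqref{gradg} and the bound on $\int\cD$, we have $z\in L^2(t_0,\infty)$. Moreover,
$F-\mu$ is bounded in $\cH^2$, hence in $C_x^{1/2}L^1_v$. By \eqref{Boltz}, $\p_tF$ is
bounded in $L^2_xL^1_v$. Interpolation shows that $z$ is uniformly continuous.
Therefore $z(t)\to0$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:acoustic}]
The semigroup $e^{t(\nu\Delta-\cA)}$ is contractive on $H^N$. Hence
\[
\|U-(\sigma^L,u^L)\|_{H^N}\ls\int_0^\infty pE_m\,dt\ls\ve^2\log(e/\ka).
\]
By Taylor's formula, $M[U]-\mu-(u\cdot v+\sigma|v|^2/\sqrt{15})\mu$ is $O(\ve^2)$ in
$\cH^N$. It remains to use \eqref{main:F}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:sharp}]
(i) Here $1/\ka\le e^{\tau_1/\ve}$, so $T_1=\ve/\ka$ in Lemma~\ref{lem:shock}. By that
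lemma and \eqref{J}, $E_m(T_1)J(T_1)\ls\ve\log(e/\ve)$, which is small. Thus
Corollary~\ref{cor:continue} applies with $t_1=T_1$. Consequently
\eqref{background} holds for every $T$ with $\bve=C\ve$ and $\Lambda=C$, where $C$
depends on $N$, the profile and $\tau_1$. For small $\ve_1$ the hypothesis of
Corollary~\ref{cor:stability} is satisfied. We conclude as in the proof of
Theorem~\ref{thm:global}.

(ii) For small $\ve$ we have $\ve/\ka\ge\ve e^{\tau_*/\ve}\ge T$, so $T_1=T$. By
Lemma~\ref{lem:shock} and Corollary~\ref{cor:stability}, $F$ exists on $[0,T]$ and
$\|R(T)\|_N\ls\ka\ls\ve^2$. Since $\rho=s^3+\int R\,dv$,
\[
\big\|\Delta\rho(T)-\sqrt{3/5}\,\Delta\bar\sigma(T)\big\|_{L^2}\ls\ve^{1+1/m}.
\]
The last statement of Lemma~\ref{lem:approx} now shows that, as $\ve\to0$,
\[
\ve^{-1}\|\Delta\rho(T)\|_{L^2}\to
\sqrt{3/5}\,\|\p_q^2W(\tau_1)\|_{L^2(\R\times\Sp^2)},
\]
uniformly in the admissible $\ka$ and $F^0$. We take
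$\mathcal I(\tau_1)=\frac12\|\p_q^2W(\tau_1)\|_{L^2(\R\times\Sp^2)}$.

It remains to see that $\mathcal I\to\infty$. Changing variables along the
characteristics of \eqref{Burgers}, we have
\[
\iint|\p_qW(\tau)|^4\,dqd\omega
=\iint\frac{|\p_q^2\Phi_0|^4}{\big(1+\frac{4\tau}{3c}\p_q^2\Phi_0\big)^3}\,dqd\omega.
\]
The smooth nonnegative function $1+\frac{4\tau_*}{3c}\p_q^2\Phi_0$ has a zero. It
vanishes there at least to second order, and $\p_q^2\Phi_0\ne0$ at that point. So the
integral on the right is infinite for $\tau=\tau_*$. By Fatou's lemma,
$\|\p_qW(\tau)\|_{L^4}\to\infty$ as $\tau\uparrow\tau_*$. An integration by parts in
$q$ gives
\[
\|\p_qW\|_{L^4}^2\le3\|W\|_{L^\infty}\|\p_q^2W\|_{L^2},
\]
and $\|W\|_{L^\infty}$ is constant in $\tau$. Hence $\mathcal I(\tau_1)\to\infty$ as
$\tau_1\uparrow\tau_*$.
\end{proof}

\end{document}
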